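# The exact round complexity of Byzantine agreement against adaptive full-information adversaries

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to constant factors and for all $t<n/3$, the expected number of rounds needed for synchronous Byzantine agreement among $n$ players when a full-information adversary adaptively corrupts $t$ of them. Put $K=t^2/n$. If the adversary may corrupt a player after seeing its current coins, the answer is $\Theta(1+K)$. If it must corrupt a player before that player tosses its coins, the answer is $\Theta(1+K/\log(2+K))$.

We also prove the Ben-Or–Linial conjecture on collective coin flipping with no logarithmic loss. In every protocol, $t$ adaptive corruptions force some outcome with probability $1-e^{-\Omega(K)}$.

All three lower bounds rest on one lemma, which adapts the argument of Alon, Gunby, He, Shmaya and Solan for identifying a deviator. It says that an adversary can reuse a hidden coalition, paying only for the information it reveals about who is in it.

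## 1. Introduction

### Model

There are $n$ players, connected by synchronous authenticated point-to-point channels. In each round, every player draws a fresh private *coin* from a finite distribution, sends messages, receives messages and updates its state. Each player has an input bit and may irrevocably decide a bit at the end of a round.

The adversary is computationally unbounded and sees everything except coins not yet drawn. It permanently corrupts at most $t$ players and chooses their messages at the end of each round. A player who is never corrupted is *honest*. We consider two adversaries.

* The **strong** adversary sees all the coins of a round. It may then corrupt players and replace their messages of that round. This is the model of [2, 8].
* The **standard** adversary activates the uncorrupted players one at a time in each round, in an order of its choice, as in [4]. An activated player draws its coin and sends its messages, which cannot be withdrawn. Corruptions may occur between activations and between rounds.

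The strong adversary can simulate the standard one.

A protocol is *correct* if honest players never decide differently and, when they all have the same input, never decide the other bit. Let $\mathrm{BA}_{\rm strong}(n,t)$ and $\mathrm{BA}_{\rm std}(n,t)$ be the infimum, over correct protocols, of the worst-case expected number of rounds until all honest players decide.

Our lower bounds also cover protocols that may err. An execution *succeeds by round $R$* if all players then uncorrupted have decided the same bit, and that bit is some player's input. Throughout,
$$K=t^2/n.$$

### Previous results

Deterministic protocols take $t+1$ rounds for $t<n/3$ [14]. Chor and Coan [5] achieved $O(t/\log n)$ expected rounds against an adaptive adversary that cannot react to the coins of the current round.

For the strong adversary, Bar-Joseph and Ben-Or [2] proved the lower bound $\Omega(t/\sqrt{n\log n})$. Dufoulon and Pandurangan [7] gave a protocol with $O(\lceil K\rceil\log n)$ rounds. In July 2026, Efron [8] proved the best known lower bound, $\Omega(K/\log n)$. This left a gap of $\log^2 n$.

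Both lower bounds corrupt players after seeing their coins. I know of no comparable bound for the standard adversary.

Ben-Or and Linial [3] conjectured that $O(\sqrt n)$ adaptive corruptions suffice to control any collective coin-flipping protocol. This was proved for one bit per player in [12], and up to polylogarithmic factors for one message per player in [11]. Haitner and Karidi-Heller [10] handled all protocols, using $\sqrt n\,\mathrm{polylog}\,n$ corruptions with failure probability about $1/\log\log n$. They asked whether the failure probability can be made $2^{-\mathrm{polylog}\,n}$.

### New results

**Theorem 1.** For $1\le t<n/3$,
$$\mathrm{BA}_{\rm strong}(n,t)=\Theta(1+K).$$
Moreover, let $t<n/2$ and $1\le R\le 10^{-5}K$. For every protocol there are inputs and a strong adversary for which the probability of success by round $R$ is at most $\exp(-K/(2\cdot10^5))$.

So when $t=\Theta(n)$, randomization saves at most a constant factor over deterministic protocols.

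**Theorem 2.** For $1\le t<n/3$,
$$\mathrm{BA}_{\rm std}(n,t)=\Theta\Big(1+\frac{K}{\log(2+K)}\Big).$$
Moreover, there are constants $c,K_0>0$ with the following property. Let $t<n/2$, $K\ge K_0$ and $1\le R\le cK/\ln K$. For every protocol there are inputs and a standard adversary for which the probability of success by round $R$ is at most $2K^{-1/8}$.

**Theorem 3.** Let $1\le t\le n$. For every finite $n$-player full-information coin-flipping protocol there are a bit $b$ and an adversary that corrupts at most $t$ players and forces the outcome $b$ with probability at least $1-e^{-K/768}$. The adversary never replaces a message after seeing it.

Theorem 3 answers the question of [10]. For $\sqrt n\le t\le n/3$, the majority protocol shows that the exponent has the right order.

*Remark.* The Chor–Coan bound $O(t/\log n)$ is stated in [7], and quoted in [8], for adversaries that see the current coins. Theorem 1 shows that it cannot hold against the strong adversary when $t=\omega(n/\log n)$. This does not conflict with [5] itself. For committee protocols the obstruction is easy to see. After seeing the tosses, an adversary can dictate the majorities of $k$ disjoint committees with $O(\sqrt{nk})$ expected corruptions. In this range of $t$, that is $o(t)$ when $k=O(t/\log n)$.

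### The idea

Alon, Gunby, He, Shmaya and Solan [1] distinguish *detecting* a deviation from *identifying* the deviator. They study a game between a deviator and a statistician. Their proof uses the factorization of likelihood ratios over players, the fact that a product of two such ratios has mean at most one, and the Cauchy–Schwarz inequality. We use the same ingredients on behalf of the deviators (Lemma 4).

That distinction is what removes the logarithm. Efron forces an event of probability $p$ at a price governed by $\log(1/p)$, which measures detection. But the coin vectors that keep a protocol undecided can be as rare as ties in a majority vote, so this accounting loses $\log n$ in every round. A tie is surprising, yet it says little about who arranged it. Proposition 8 proves a general form of this observation.

We also borrow valency and chain arguments from [2, 6, 9]. From [10] we borrow gentle attacks by a random coalition and the separate treatment of large jumps.

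## 2. The concealment lemma

Fix a finite rooted tree and $0<\rho<1$. A random subset of $[n]$ is *$\rho$-random* if it contains each element independently with probability $\rho$.

A **plan** at an internal node $h$ consists of:

* a finitely supported joint law of a *secret* $\sigma$, a child $Z$ of $h$, and a set $T\subseteq[n]$ of *touched* players;
* a $\rho$-random set $U$ that is a function of $\sigma$;
* *reference weights* $Q_h(z)\ge0$ on the children, with sum at most $1$ and positive on the support of $Z$.

The **cost** of the plan is the random variable
$$\Gamma=|T\setminus U|+\ln\frac{\Pr(Z\mid\sigma)}{Q_h(Z)} .$$
Think of $U$ as a hidden coalition. The first term counts the other players needed. The second measures the evidence that $Z$ gives about the secret.

Suppose every internal node has a plan. A **strategy** walks from the root to a leaf. At each node it *chooses* a possible value of the secret, as a function of the past. Then $(Z,T)$ is drawn from its conditional law given that value, and the walk moves to $Z$. Let $T^*$ be the union of all touched sets, and let $N=|T^*|$.

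**Lemma 4.** Let $0<\varepsilon\le1$. Let $V$ be a positive function on the nodes such that the plan at every internal node $h$ satisfies
$$\mathbb E\big[e^{\varepsilon\Gamma}V(Z)\big]\le V(h).$$
Then some strategy satisfies, for all $y>0$,
$$\Pr\big[e^{\varepsilon N}V(\mathrm{leaf})\ge y\big]\le\big(e^{3\varepsilon\rho n}\,V(\mathrm{root})/y\big)^{1/2}.$$

The hypothesis uses a fresh coalition at every node, whereas the conclusion pays the term $\rho n$ only once.

*Proof.* Put $\lambda=\varepsilon/2$. For a node $h$ and $S\subseteq[n]$, define $W(h,S)$ by
$$e^{\lambda W(h,S)}=\min\ \mathbb E\big[e^{\lambda|T^*\setminus S|}\,V(\mathrm{leaf})^{1/2}\big],$$
where the minimum is over the finitely many strategies started at $h$. Adding an element to $S$ lowers $|T^*\setminus S|$ by at most one, so
$$W(h,S\cup\{i\})\ge W(h,S)-1. \tag{1}$$
A strategy may choose any secret and then continue optimally. Hence, for every fixed $S$ and every value of $\sigma$,
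$$e^{\lambda W(h,S)}\le\mathbb E\big[e^{\lambda(|T\setminus S|+W(Z,S))}\mid\sigma\big]. \tag{2}$$

Let $\mu$ be the product law on subsets of $[n]$ under which each element is present with odds $e\rho/(1-\rho)$. Then $\mathbb E_\mu|S|\le3\rho n$. Define
$$\Psi(h)=\ln\sum_S\mu(S)e^{W(h,S)},\qquad \nu_h(S)=\mu(S)e^{W(h,S)-\Psi(h)} .$$
Each $\nu_h$ is a probability distribution. We prove by backward induction that $e^{\varepsilon\Psi(h)}\le V(h)$. Equality holds at the leaves.

Let $h$ be internal. By (1), $\nu_h(S\cup\{i\})/\nu_h(S)\ge\rho/(1-\rho)$ whenever $i\notin S$. So under $\nu_h$ each element is present with conditional probability at least $\rho$, whatever is known about the others. Revealing elements one at a time, we can couple $S\sim\nu_h$ with a $\rho$-random $U$ so that $U\subseteq S$.

Given $(U,S)$, draw $(\sigma,Z,T)$ from the plan conditioned on $U$. Then $(\sigma,Z,T)$ has the law of the plan, and $(Z,T)$ is independent of $S$ given $\sigma$. Consider the product of likelihood ratios
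$$\Lambda=\frac{\nu_Z(S)}{\nu_h(S)}\cdot\frac{Q_h(Z)}{\Pr(Z\mid\sigma)} .$$
Averaging first over $Z$ and then over $(S,\sigma)$ gives
$$\mathbb E\Lambda\le\sum_zQ_h(z)\sum_S\nu_z(S)\le1 .$$
From (2) and $U\subseteq S$,
$$1\le\mathbb E\,e^{\lambda(|T\setminus U|+W(Z,S)-W(h,S))}=\mathbb E\big[e^{\lambda(\Gamma+\Psi(Z)-\Psi(h))}\Lambda^{\lambda}\big].$$
Apply Cauchy–Schwarz, using $\mathbb E\Lambda^{\varepsilon}\le(\mathbb E\Lambda)^\varepsilon\le1$. With the induction hypothesis this gives
$$e^{\varepsilon\Psi(h)}\le\mathbb E\,e^{\varepsilon(\Gamma+\Psi(Z))}\le\mathbb E\big[e^{\varepsilon\Gamma}V(Z)\big]\le V(h).$$

Finally, (1) and Jensen's inequality give
$$W(\mathrm{root},\emptyset)\le\mathbb E_\mu\big[W(\mathrm{root},S)+|S|\big]\le\Psi(\mathrm{root})+3\rho n .$$
So an optimal strategy for $S=\emptyset$ satisfies
$$\mathbb E\big[(e^{\varepsilon N}V(\mathrm{leaf}))^{1/2}\big]\le\big(e^{3\varepsilon\rho n}V(\mathrm{root})\big)^{1/2}.$$
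Markov's inequality finishes the proof. ∎

In each application, and for each value of the secret, the adversary can produce the conditional law of $(Z,T)$ by corrupting the players in $T$. When a plan needs the honest coin of an already corrupted player, the adversary draws that coin itself. It abandons the attack if it is about to exceed its budget.

## 3. Collective coin flipping

A coin-flipping protocol is a finite tree whose leaves are labelled $0$ or $1$. Each internal node $h$ has a speaker and a distribution $P_h$ on its children, which we may assume has full support. A player may speak many times. At each node the adversary either lets the speaker draw from $P_h$, or corrupts the speaker and chooses the child.

This description covers protocols with private coins. Take $P_h$ to be the law of the next message given the transcript. For an uncorrupted speaker, this remains the correct law under any attack that looks only at the transcript.

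### Scores and the push

Fix $0<\rho<1$ and $L>0$. Give a leaf the *score* $\theta=L$ if its label is $1$, and $\theta=-L$ otherwise. Working upwards, call a node *wide* if two of its children have scores differing by more than $\rho$, and *narrow* otherwise.

* The score of a wide node is the midpoint of the largest and smallest scores of its children.
* The score of a narrow node is the $P_h$-average of the scores of its children.

For a child $z$ of $h$, write $d(z)=\theta(z)-\theta(h)$. The **push towards $1$** is the following plan, with secret $\sigma=U$.

* At a wide node, touch the speaker and select a fixed child of largest score. Let $Q_h$ be the point mass at that child, and put $a(h)=1$.
* At a narrow node, $|d|\le\rho$ and $\mathbb E_{P_h}d=0$. If the speaker is in $U$, touch it and draw $Z$ from $(1+d/\rho)P_h$. Otherwise let it draw from $P_h$. Put $Q_h=P_h$ and $a(h)=\mathbb E_{P_h}[d^2]/\rho$.

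The push towards $0$ is defined in the same way from $-\theta$.

We claim that the push towards $1$ satisfies, at every internal node,
$$\mathbb E\,e^{\Gamma}\le e^{a(h)},\qquad \mathbb E\,e^{-d(Z)}\le e^{-\rho a(h)/4}. \tag{3}$$
At a wide node, $\Gamma\le1$ and $d(Z)>\rho/2$, so both hold. At a narrow node,
$$\mathbb E\,e^\Gamma=1-\rho+\rho\,\mathbb E_{P_h}(1+d/\rho)^2=1+a(h).$$
The unconditional law of $Z$ is $(1+d)P_h$. For $|d|\le1$,
$$1-(1+d)e^{-d}=d^2\int_0^1se^{-sd}\,ds\ge(1-2/e)\,d^2\ge d^2/4 .$$
Hence $\mathbb E\,e^{-d(Z)}\le1-\rho a(h)/4$, which proves (3).

### Proof of Theorem 3

Take $\rho=t/(12n)$, $\varepsilon=\rho/8$ and $L=\varepsilon t$. By symmetry assume $\theta(\mathrm{root})\ge0$, and use the push towards $1$. By Cauchy–Schwarz, Jensen and (3),
$$\mathbb E\,e^{\varepsilon\Gamma-d(Z)/2}\le(\mathbb E\,e^{\Gamma})^{\rho/8}\,(\mathbb E\,e^{-d(Z)})^{1/2}\le1 .$$
So Lemma 4 applies with $V=e^{-\theta/2}$, and $V(\mathrm{root})\le1$.

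If the outcome is $0$, or if $N>t$, then $e^{\varepsilon N}V(\mathrm{leaf})\ge e^{\varepsilon t/2}$. Since $3\rho n=t/4$, the probability that either happens is at most $e^{-\varepsilon t/8}=e^{-K/768}$. ∎

## 4. Keeping an agreement protocol undecided

Fix a protocol, a horizon $R$ and $1\le t<n/2$. Our adversaries make no corruptions after the end of round $R$.

We need only finitely many states. At time $0$, a player's state is its input. The states at time $r+1$ are those obtained from a time-$r$ state, a coin, and incoming messages each of which its sender would send from some time-$r$ state with some coin. Transitions that the protocol leaves undefined are fixed arbitrarily.

A player can draw one coin for each of its possible states and use only the relevant one. So we may assume that the coin vector of a round has a law $P$ that does not depend on the states. It is a product law with full support on a finite set $\Omega=\prod_i\Omega_i$. We suppress the dependence on the round.

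A *configuration* is any vector of states of the same time. The states need not be mutually consistent. Let $F(c,x)$ be the configuration that follows $c$ when everybody obeys the protocol with coins $x$.

Each configuration gets a *valence* $v(c)\in\{0,1\}$. At time $R$, put $v(c)=1$ if and only if more than $n/2$ players have decided $1$. At earlier times, $v(c)$ will be defined from the function
$$f_c(x)=v(F(c,x)),$$
in one way in Section 5 and in another in Section 6.

A **fork** is a pair $(c^0,c^1)$ of configurations with $v(c^b)=b$ that differ only in the state of one player $p$, the *pivot*. An execution is *at* this fork if $p$ is corrupted and every uncorrupted player $i$ has state $c^0_i=c^1_i$.

Write $f^b=f_{c^b}$. A player $p'$ is **critical** at $z\in\Omega$ if one of the following holds:

* $p'=p$ and $f^0(z)\ne f^1(z)$;
* changing coordinate $p'$ of $z$ can change the value of $f^0$ or of $f^1$.

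**Lemma 5.** Suppose the execution is at a fork at time $r<R$, and $p'$ is critical at $z$. Suppose that in the next round every uncorrupted player $i$ draws $z_i$, and that the adversary controls the messages of all other players, including $p'$. Then, with at most one further corruption at the end of the round, it can reach a fork at time $r+1$. The new fork depends only on the old fork, $z$ and $p'$.

*Proof.* There are pairs $(c,z)$ and $(c',z')$, with $c,c'\in\{c^0,c^1\}$, that differ only at player $p'$ and satisfy $v(F(c,z))\ne v(F(c',z'))$. Let $w^j$ agree with $F(c',z')$ on players $1,\dots,j$ and with $F(c,z)$ on the rest. Choose $j$ with $v(w^{j-1})\ne v(w^j)$. These two configurations, suitably ordered, form a fork with pivot $j$.

Uncorrupted players have the same state and coin in both pairs. The corrupted players send the messages prescribed by $(c',z')$ to players $1,\dots,j$, and those prescribed by $(c,z)$ to the rest. Every uncorrupted player $i$ then has state $w_i^j$. Finally, corrupt $j$. ∎

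There are two cases to treat.

**Case A: $v$ is not constant on input vectors.** Changing inputs one at a time gives a fork at time $0$. We start there, corrupting its pivot. It suffices to be at a fork at time $R$ with at most $t$ corruptions.

Indeed, exactly $\lfloor n/2\rfloor$ non-pivots have then decided $1$, and $\lceil n/2\rceil-1$ have not. At most $t-1$ non-pivots are corrupted. So both groups contain an uncorrupted player, and the execution has not succeeded.

**Case B: $v\equiv b$ on input vectors.** Give every player the input $1-b$. It suffices that, at time $R$, the uncorrupted players' states agree with a configuration of valence $b$.

Indeed, if $b=1$, some uncorrupted player has decided $1$, although all inputs were $0$. If $b=0$, some uncorrupted player has not decided $1$, although all inputs were $1$.

## 5. The lower bound for the strong adversary

Two points of $\Omega$ are *adjacent* if they differ in exactly one coordinate. Call $B\subseteq\Omega$ a **separator** if $\Omega\setminus B$ is a disjoint union $B_0\cup B_1$, where $P(B_0),P(B_1)\le1/2$ and no point of $B_0$ is adjacent to a point of $B_1$. Since $\Omega$ is connected, a separator is nonempty.

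We show that the adversary can steer the coins into any separator at a cost that does not depend on $P(B)$.

### A law on the separator that looks nearly honest

Norms and inner products are those of $L^2(P)$. For $J\subseteq[n]$, write $q_J=\mathbb E_P[q\mid x_J]$. We use the equilibrium measure of classical potential theory.

**Lemma 6.** Every separator $B$ supports a probability distribution $Q=qP$ with the following property. If $0<s\le1$ and $J$ omits each coordinate independently with probability $s$, then
$$\mathbb E_J\|q_J\|^2\le3/s .$$

*Proof.* Let $E_i$ average out coordinate $i$. The $E_i$ are commuting orthogonal projections. So $\Delta=\sum_i(I-E_i)$ has nonnegative integer eigenvalues, and its kernel consists of the constants. Therefore
$$\mathcal E(u):=\langle u,\Delta u\rangle=\tfrac12\sum_i\mathbb E\big(u(X)-u(X^{(i)})\big)^2\ge\operatorname{Var}u,$$
where $X\sim P$ and $X^{(i)}$ is $X$ with coordinate $i$ resampled.

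Let $G=(I+\Delta)^{-1}$. Among probability densities supported on $B$, let $q$ minimize $\langle q,Gq\rangle$, and let $\kappa>0$ be the minimum. Perturbing $q$ towards a point mass in $B$ shows that $Gq\ge\kappa$ on $B$. Thus $u=Gq/\kappa$ satisfies
$$u\ge1\text{ on }B,\qquad\|u\|^2+\mathcal E(u)=1/\kappa .$$

The function $w=(1-u)_+$ vanishes on $B$. Put $w_b=w\mathbf 1_{B_b}$. Since no edge joins $B_0$ to $B_1$,
$$\mathcal E(w_0)+\mathcal E(w_1)=\mathcal E(w)\le\mathcal E(u).$$
Since $P(B_b)\le1/2$, Cauchy–Schwarz gives $(\mathbb Ew_b)^2\le\|w_b\|^2/2$. Hence $\|w_b\|^2\le2\operatorname{Var}w_b\le2\mathcal E(w_b)$, and so $\|w\|^2\le2\mathcal E(u)$. As $u+w\ge1$ everywhere,
$$1\le\|u\|+\sqrt{2\mathcal E(u)}\le\sqrt{3/\kappa}.$$
Thus $\kappa\le3$.

Finally, $\mathbb E_J\|q_J\|^2=\big\langle q,\prod_i((1-s)I+sE_i)\,q\big\rangle$. On the $k$-eigenspace of $\Delta$, this product acts as $(1-s)^k$. Also
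$$(1+k)(1-s)^k\le\sum_{j=0}^k(1-s)^j\le1/s.$$
Hence $\mathbb E_J\|q_J\|^2\le\langle q,Gq\rangle/s\le3/s$. ∎

### Changing one coordinate

In the next lemma, $\xi$ indicates membership in the hidden coalition.

**Lemma 7.** Let $P$ and $Q=qP$ be distributions on a finite set, and let $0<r<1$. There is a joint law of $(\xi,X,Z)$ in which $\xi\sim\mathrm{Bernoulli}(r)$ and $X\sim P$ are independent, $Z\sim Q$, and
$$\gamma=\mathbf 1\{\xi=0,\ Z\ne X\}+\ln\frac{\Pr(Z\mid\xi)}{Q(Z)}$$
satisfies
$$\mathbb E\big[e^{r\gamma/96}\,q(Z)^{-1/4}\big]\le1 .$$

*Proof.* Let $g=q-1$, and let $\tilde g$ be $g$ clipped to the interval $[-rq,rq]$. Put
$$\beta=\mathbb E_P|g-\tilde g|=\mathbb E_P(|g|-rq)_+ .$$
Then $|\mathbb E_P\tilde g|\le\beta$. Scale down either the positive or the negative part of $\tilde g$ to obtain a function $\varphi$ with
$$\mathbb E_P\varphi=0,\qquad|\varphi|\le|\tilde g|\le rq,\qquad\mathbb E_P|g-\varphi|\le2\beta .$$

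Given $\xi=0$, let $Z$ have density $q-\varphi$, maximally coupled with $X$. Then $\Pr(Z\ne X\mid\xi=0)\le\beta$. Given $\xi=1$, let $Z$ have density $q+(1-r)\varphi/r$, independently of $X$. Both are probability densities, and their mixture is $q$.

The ratio $Y=\Pr(Z\mid\xi)/Q(Z)$ is at most $2$. Direct calculation, with the convention $0/0=0$, gives
$$\mathbb EY=1+\frac{1-r}{r}\,\mathbb E_P[\varphi^2/q].$$
Therefore
$$\mathbb E\,e^\gamma\le\mathbb EY+2(e-1)\beta\le1+4\,\mathbb E_P\Big[\frac{\tilde g^2}{rq}+(|g|-rq)_+\Big]=1+4\,\mathbb E_P\frac{g^2}{\max(|g|,rq)} .$$
We have $(\sqrt q+1)^2\le2(q+1)\le6\max(|g|,q)$. So the last integrand is at most $6(\sqrt q-1)^2/r$. With $H=1-\mathbb E_P\sqrt q$, this gives $\mathbb E\,e^\gamma\le1+48H/r$.

By Jensen, $\mathbb E\,e^{r\gamma/48}\le e^H$. Also $\mathbb E\,q(Z)^{-1/2}=1-H\le e^{-H}$. Cauchy–Schwarz completes the proof. ∎

### Steering into a separator

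**Proposition 8.** For every integer $m\ge2$ there is $\rho\le2^{1-m}$, depending only on $m$, with the following property. For every separator $B$ there is a joint law of $(\sigma,X,Z)$ such that:

* $X\sim P$ is independent of $\sigma$, and $Z\in B$;
* $\sigma$ determines a $\rho$-random set $U$;
* with $T=\{i:Z_i\ne X_i\}$ and the reference $Q$ of Lemma 6, the cost satisfies $\mathbb E\,e^{\varepsilon\Gamma}\le e$ for $\varepsilon=2^{-m}/240$.

*Proof.* Give the players independent *levels* $\ell_i\in\{0,\dots,m\}$, with $\Pr(\ell_i\ge j)=4^{-j}$ for $0\le j\le m$. Put $r_j=2^{j-m}$. Given the levels, draw independent bits $\xi_i\sim\mathrm{Bernoulli}(r_{\ell_i})$.

Let $\sigma=(\ell,\xi)$ and $U=\{i:\xi_i=1\}$. Then $U$ is $\rho$-random with $\rho\le\sum_j4^{-j}2^{j-m}\le2^{1-m}$. Draw $X\sim P$ independently of $\sigma$.

We build $Z$ one coordinate at a time, as in Marton's coupling [13]. Take the players in increasing order of level, breaking ties by index. At player $i$, let $q_iP_i$ be the conditional law under $Q$ of coordinate $i$, given the coordinates of $Z$ already chosen.

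* If $\ell_i<m$, draw $Z_i$ given $(\xi_i,X_i)$ according to Lemma 7, applied to $P_i$, $q_i$ and $r_{\ell_i}$. Let $\gamma_i$ be the variable in that lemma.
* If $\ell_i=m$, then $\xi_i=1$. Draw $Z_i$ from $q_iP_i$ and put $\gamma_i=0$.

Given $\ell$, the pair $(\xi_i,X_i)$ is independent of all earlier steps. So $Z$ has law $Q$ for every value of $\ell$. Both $\Pr(Z\mid\sigma)$ and $Q(Z)$ factor along the chosen order, which gives $\Gamma=\sum_i\gamma_i$.

Fix $j<m$. Put $\Gamma_j=\sum_{i:\ell_i=j}\gamma_i$ and $J=\{i:\ell_i\le j\}$. Since $J$ is an initial segment of the order, $q_J(Z)=\prod_{i\in J}q_i(Z_i)$.

Condition on $\ell$ and take conditional expectations step by step. At level $j$ use Lemma 7. At lower levels use $\mathbb E\,q_i(Z_i)^{-1/4}=\mathbb E_{P_i}q_i^{3/4}\le1$. This yields
$$\mathbb E\big[e^{r_j\Gamma_j/96}\,q_J(Z)^{-1/4}\big]\le1 .$$
Since $Z$ is independent of $J$, Lemma 6 gives
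$$\mathbb E\,q_J(Z)=\mathbb E_J\|q_J\|^2\le3\cdot4^{j+1}.$$
Hölder's inequality, with weights $4/5$ and $1/5$, now gives
$$\mathbb E\,e^{r_j\Gamma_j/120}\le(3\cdot4^{j+1})^{1/5}.$$

We have $\varepsilon\Gamma=\sum_{j<m}2^{-j-1}\,(r_j\Gamma_j/120)$, and the weights $2^{-j-1}$ sum to less than $1$. A second use of Hölder gives
$$\mathbb E\,e^{\varepsilon\Gamma}\le\prod_{j\ge0}(3\cdot4^{j+1})^{2^{-j-1}/5}=48^{1/5}<e.\qquad∎$$

### Proof of the lower bound in Theorem 1

Before time $R$, put $v(c)=1$ if and only if $P(f_c=1)>1/2$. Then $P(f_c\ne v(c))\le1/2$ for every $c$.

*Case A.* At a fork, let $B$ be the set of coin vectors at which some player is critical. Outside $B$ we have $f^0=f^1$. Let $B_b$ be the part of $\Omega\setminus B$ where both equal $b$. No edge joins $B_0$ to $B_1$, and $P(B_b)\le P(f^{1-b}=b)\le1/2$. So $B$ is a separator.

Form a tree of depth $R$ whose nodes carry forks. A node has one child for each $z\in B$. That child carries the fork given by Lemma 5, for a fixed choice of critical player at $z$. Use Proposition 8 as the plan at every internal node.

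The strong adversary can carry out this plan for any chosen secret. It observes $X$ and draws $Z$ from its conditional law given $(\sigma,X)$. It then corrupts $T$ and the critical player, and applies Lemma 5. After $R$ rounds it is at a fork, having corrupted at most $N+2R+1$ players.

*Case B.* Let the nodes carry configurations $c$ of valence $b$. The set $B=\{z:f_c(z)=b\}$ is a separator, with $B_1=\emptyset$. The child $z$ carries $F(c,z)$. Use the same plans, with the corrupted players sending the messages prescribed by $(c,Z)$.

In both cases, choose $m$ with $t/(48n)<2^{-m}\le t/(24n)$. Then $3\rho n\le t/4$ and $\varepsilon t/8>K/92160$. Lemma 4, with $V(h)=e^{R-\mathrm{depth}(h)}$, gives a strategy with
$$\Pr[N\ge t/2]\le\exp\Big(\frac R2-\frac{\varepsilon t}8\Big)\le\exp\Big(-\frac{K}{2\cdot10^5}\Big).$$
Since $1\le R\le10^{-5}t$, we have $2R+1\le t/2$. So whenever $N<t/2$, the attack stays within budget and the execution does not succeed.

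For $K\ge10^5$, taking $R=\lfloor10^{-5}K\rfloor$ shows that a correct protocol needs $\Omega(K)$ expected rounds. For smaller $K$, use the fact that every protocol needs one round. ∎

## 6. The lower bound for the standard adversary

Let $K$ be large, and put
$$\rho=\frac t{24n},\qquad L=2\ln K,\qquad A=\frac{8L}\rho .$$
Regard $f_c$ as a coin-flipping protocol in which players $1,\dots,n$ announce their coins in order. Put $v(c)=1$ if the root of this protocol has nonnegative score, and $v(c)=0$ otherwise.

### One push

Run the push of Section 3 towards $v(c)$, using a single $\rho$-random set $U$ for the whole round. Each player speaks once, so (3) holds at each step conditionally on the earlier steps.

*Truncate* the push by stopping all interference at the first node where the running sum of $a(h)$, including that node, exceeds $A$. The truncated push touches at most $A$ players outside $U$.

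Let $X\sim P$ be the vector of honest coins, and let $Y$ be the output, so that $Y_i=X_i$ for untouched $i$. We claim that
$$\Pr[f_c(Y)\ne v(c)]\le K^{-2}. \tag{4}$$
By symmetry, suppose $v(c)=1$. For the untruncated push, (3) gives
$$\mathbb E\exp\Big(-\theta(\mathrm{leaf})+\frac\rho4\sum_h a(h)\Big)\le1,$$
where the sum is along the path. The exponent is at least $L$ if the leaf has label $0$, and also if the sum exceeds $A$. Markov's inequality gives (4).

For $0\le j\le n$, put $Y^j=(Y_1,\dots,Y_j,X_{j+1},\dots,X_n)$. This is the output of the truncated push when it is also stopped after step $j$. Let $Q^j$ be the law on $\Omega$ that uses $Q_h$ at the nodes where this stopped push is active, and the honest law elsewhere. Whether the push is active depends only on the node and on $j$, so $Q^j$ does not depend on $U$.

The ratio $\Pr(Y^j\mid U)/Q^j(Y^j)$ has one factor for each active node on the path. By (3), that factor has conditional mean at most $e^{a(h)}$. The sum of $a(h)$ over these nodes is always at most $A$. Therefore
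$$\mathbb E_U\sum_z\frac{\Pr(Y^j=z\mid U)^2}{Q^j(z)}=\mathbb E\,\frac{\Pr(Y^j\mid U)}{Q^j(Y^j)}\le e^A. \tag{5}$$

### The plan at a fork

Let $\sigma=U$. Run the truncated pushes for $f^0$ and $f^1$ side by side, with the same $U$ and the same $X$. At step $i$, each push decides whether to touch $i$ without seeing $X_i$.

* If neither push touches $i$, the adversary activates $i$, and both pushes use its coin $X_i$.
* Otherwise the adversary corrupts $i$ before activation and draws $X_i$ itself. A push that does not touch $i$ uses this $X_i$.

A standard adversary can do this. Let $T$ be the set of players touched by either push, so $|T\setminus U|\le2A$. Write $Y^{b,j}$ and $Q^{b,j}$ for the vectors and laws that belong to $f^b$. Every $Y^{b,j}$ agrees with $X$ outside $T$.

If $f^b(Y^{b,n})\ne b$ for some $b$, let $Z$ be a failure leaf $\bot$. By (4), this has probability at most $2K^{-2}$. Otherwise the sequence
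$$f^0(Y^{0,n}),\dots,f^0(Y^{0,0}),\ f^1(Y^{1,0}),\dots,f^1(Y^{1,n})$$
starts at $0$ and ends at $1$. Note that $Y^{0,0}=Y^{1,0}=X$. Consider the first change of value. There are two possibilities.

* We have $f^0(X)\ne f^1(X)$. Then the pivot is critical at $X$. Put $Z=(0,0,X)$.
* We have $f^b(Y^{b,j})\ne f^b(Y^{b,j-1})$ for some $b$ and $j\ge1$. Then $j\in T$, and $j$ is critical at $Y^{b,j}$. Put $Z=(b,j,Y^{b,j})$.

In both cases the adversary already controls the messages of the critical player. So Lemma 5 leads to a new fork, determined by the old fork and $Z$.

Let $M=2n+3$. Give $\bot$ the reference weight $1/M$, and give $(b,j,z)$ the weight $Q^{b,j}(z)/M$. We have $\Pr(Z=(b,j,z)\mid U)\le\Pr(Y^{b,j}=z\mid U)$. So (5) gives
$$\mathbb E\,e^\Gamma\le e^{2A}\big(M+M(2n+2)e^A\big)\le e^D,\qquad\text{where } D=3A+2\ln M .$$

In Case B, run only the push towards $b$. Let $Z=(b,n,Y^{b,n})$ if it succeeds, and $Z=\bot$ otherwise. The same bounds hold.

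### Proof of the lower bound in Theorem 2

Since $n=K(n/t)^2$, we have $D=O((n/t)\ln K)$. So for a small constant $c$, the condition $R\le cK/\ln K$ implies
$$DR\le t/8,\qquad R\le K,\qquad R+1\le t/2.$$

Put $\varepsilon=(\ln K)/t$, which is at most $1/2$. Let $V(\bot)=\sqrt K$. At any other node, with $s$ rounds remaining, let
$$V=e^{\varepsilon Ds}(1+2s/K)^{1/2}.$$
By Cauchy–Schwarz and Jensen,
$$\mathbb E\big[e^{\varepsilon\Gamma}V(Z)\big]\le e^{\varepsilon D}\Big(e^{2\varepsilon D(s-1)}\Big(1+\frac{2(s-1)}K\Big)+\frac2K\Big)^{1/2}\le V(h).$$
So Lemma 4 applies, with $V(\mathrm{root})\le\sqrt3\,e^{\varepsilon t/8}$ and $3\rho n=t/8$.

If the walk ends at $\bot$, or if $N\ge t/2$, then $e^{\varepsilon N}V(\mathrm{leaf})\ge e^{\varepsilon t/2}$. The probability that either happens is at most
$$\big(\sqrt3\,e^{-\varepsilon t/4}\big)^{1/2}\le2K^{-1/8}.$$
Otherwise the adversary corrupts at most $N+R+1\le t$ players, and the execution does not succeed by round $R$. The bound on expected rounds follows as in Section 5. ∎

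## 7. Matching protocols

Let $t<n/3$. We use the usual reduction of agreement to a common coin [5, 7, 15]. Each player holds a bit, initially its input, and repeats the following *phase*. All messages go to everybody, including the sender.

1. Send the current bit. A player that receives $n-t$ copies of $b$ *proposes* $b$.
2. Send the proposal, if any. A player that receives $t+1$ proposals for $b$ adopts $b$ and is *locked* for this phase. With $n-t$ proposals for $b$, it also decides $b$.
3. Run a constant-round coin routine. Each unlocked player adopts its output.

Any two sets of $n-t$ senders share an honest player. So all players uncorrupted at the end of step 1 who propose a bit propose the same bit $b^*$. Put $b^*=0$ if there is no such proposal. Thus $b^*$ is fixed before the coin routine starts, and honest players can lock only on $b^*$.

If all honest players begin a phase with the same bit, they all keep it and decide it. If an honest player decides $b$, then at least $n-2t>t$ honest players proposed $b$, so all honest players lock on $b$. The protocol is therefore correct for any coin routine.

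Call a phase *good* if the coin routine gives $b^*$ to every honest player. All honest players decide by the end of the phase after a good one. We group the phases into *epochs* of $k$ phases. If every epoch contains a good phase with probability at least $1/2$, given the past, then the expected number of rounds is $O(k)$.

### The upper bound in Theorem 1

We use the committee coin of [7], with fewer committees. Let $k=\lceil C(1+K)\rceil$ for a large constant $C$. If $k>n$, use the deterministic $(t+1)$-round protocol of [14].

Otherwise, fix $k$ disjoint committees of size $g=\lfloor n/k\rfloor\ge n/(2k)$. In phase $r$ of an epoch, the members of committee $r$ send uniform random signs. A player outputs $1$ if the sum of the signs it receives is positive, and $0$ otherwise.

For the analysis, let corrupted members also draw signs. Call a phase *lucky* if the true sum is at least $\sqrt g/2$ in the direction of $b^*$. The sum is symmetric, with second moment $g$ and fourth moment at most $3g^2$. By the Paley–Zygmund inequality, a phase is lucky with probability at least $3/32$, independently of the past.

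A lucky phase is good unless at least $\sqrt g/4$ members of its committee are corrupted. For large $C$, the number of such committees is at most
$$4t/\sqrt g\le4\sqrt{2kK}\le k/20.$$
By Chebyshev's inequality, more than $k/20$ phases of the epoch are lucky with probability at least $1/2$. ∎

### The upper bound in Theorem 2

For bounded $K$ the previous protocol suffices. So let $K$ be large; $o(1)$ refers to $K\to\infty$. We use a coin that is biased to one side, an idea used for crash faults in [2]. Put
$$k=\Big\lceil\frac{40000\,K}{\ln K}\Big\rceil,\qquad m=\frac n{4k},\qquad s=\frac{8t}k .$$
Then $s^2/m=256K/k$. So $s^2/m\to\infty$ and $144\,s^2/m\le\ln K$.

In phase $r$ of an epoch, the coin routine is as follows.

* A player that has not yet shouted in this epoch *shouts* to everybody with probability $p_r=1/(4k-r+1)$.
* In the next round, each player *echoes* the names of those it has just heard shouting for the first time in this epoch.
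* A player *accepts* a name if $n-t$ players echo it in this round. It outputs $1$ if it accepts at least $m+s$ names, and $0$ otherwise.

Let $H_r$ count the players who shout in phase $r$ while uncorrupted. Their messages cannot be withdrawn, so all honest players accept their names.

Let $D_r$ count the other names accepted by some honest player in phase $r$. These names belong to corrupted players. Honest players cannot accept the same name in two different phases of an epoch, because some honest player would have had to echo it twice. Hence $\sum_rD_r\le t$. Every honest player accepts between $H_r$ and $H_r+D_r$ names in phase $r$.

For the analysis, let corrupted players keep drawing their prescribed coins. The phases $\tau_i$ in which the players are told to shout can then be viewed as independent and uniform on $\{1,\dots,4k\}$. Values above $k$ mean no shout. Whether $\tau_i=r$ is revealed only by the coin of phase $r$.

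*Phases with $b^*=0$.* We have $H_r\le\#\{i:\tau_i=r\}$, a binomial variable with mean $m$. By Chebyshev,
$$\Pr[H_r\ge m+s/2]\le4m/s^2=o(1).$$
By Markov, with probability $1-o(1)$ at most $k/4$ phases have $H_r\ge m+s/2$. At most $2t/s=k/4$ phases have $D_r\ge s/2$. Every other phase with $b^*=0$ is good. So with probability $1-o(1)$, either some phase is good or at least $k/2$ phases have $b^*=1$.

*Phases with $b^*=1$.* The number $\#\{i:\tau_i\ge r\}$ has mean $m/p_r\ge3n/4$. Call phase $r$ *regular* if this number is at least $m/p_r-t$. Regularity is determined before the phase begins. By Hoeffding's inequality, all phases are regular with probability at least $1-ke^{-2K}=1-o(1)$.

In a regular phase, the adversary must activate at least $u=\lceil m/p_r-2t\rceil\ge n/12$ uncorrupted players who have not yet shouted. Whatever it does, the first $u$ of them shout independently with probability $p_r$. So, given the past, $H_r$ stochastically dominates $\mathrm{Bin}(u,p_r)$.

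Slud's inequality [16] states that, for $p\le1/4$ and an integer $j$ with $up\le j\le u$,
$$\Pr[\mathrm{Bin}(u,p)\ge j]\ge1-\Phi\Big(\frac{j-up}{\sqrt{up(1-p)}}\Big),$$
where $\Phi$ is the standard normal distribution function. Take $j=\lceil m+s\rceil$. For large $K$ we have $p_r\le1/(3k)\le1/4$, and
$$m-s\le up_r\le m,\qquad j\le m+2s\le u,\qquad up_r(1-p_r)\ge m/16 .$$
So in a regular phase, given the past,
$$\Pr[H_r\ge m+s]\ge1-\Phi(12s/\sqrt m)\ge1-\Phi(\sqrt{\ln K})\ge K^{-2/3}.$$

When $b^*=1$, the event $H_r\ge m+s$ makes the phase good. The probability that at least $k/2$ regular phases have $b^*=1$ and none of them is good is therefore at most $(1-K^{-2/3})^{k/2}=o(1)$.

Hence every epoch contains a good phase with probability $1-o(1)$, and the protocol takes $O(K/\log K)$ expected rounds. ∎

## References

1. N. Alon, B. Gunby, X. He, E. Shmaya, E. Solan. Identifying the deviator. arXiv preprint, March 2022.
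2. Z. Bar-Joseph, M. Ben-Or. A tight lower bound for randomized synchronous consensus. *PODC*, 1998.
3. M. Ben-Or, N. Linial. Collective coin flipping, robust voting schemes and minima of Banzhaf values. *FOCS*, 1985.
4. R. Canetti. Security and composition of multiparty cryptographic protocols. *J. Cryptology* 13, 2000.
5. B. Chor, B. Coan. A simple and efficient randomized Byzantine agreement algorithm. *IEEE Trans. Software Eng.* 11, 1985.
6. B. Chor, M. Merritt, D. Shmoys. Simple constant-time consensus protocols in realistic failure models. *J. ACM* 36, 1989.
7. F. Dufoulon, G. Pandurangan. Improved Byzantine agreement under an adaptive adversary. arXiv:2506.04919, 2025.
8. Y. Efron. Settling the round complexity of Byzantine agreement against a full-information, adaptive adversary. arXiv:2607.14413, 2026.
9. M. Fischer, N. Lynch, M. Paterson. Impossibility of distributed consensus with one faulty process. *J. ACM* 32, 1985.
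10. I. Haitner, Y. Karidi-Heller. A tight lower bound on adaptively secure full-information coin flip. *FOCS*, 2020; arXiv:2005.01565.
11. Y. T. Kalai, I. Komargodski, R. Raz. A lower bound for adaptively-secure collective coin-flipping protocols. *DISC*, 2018.
12. D. Lichtenstein, N. Linial, M. Saks. Some extremal problems arising from discrete control processes. *Combinatorica* 9, 1989.
13. K. Marton. A simple proof of the blowing-up lemma. *IEEE Trans. Inform. Theory* 32, 1986.
14. M. Pease, R. Shostak, L. Lamport. Reaching agreement in the presence of faults. *J. ACM* 27, 1980.
15. M. Rabin. Randomized Byzantine generals. *FOCS*, 1983.
16. E. Slud. Distribution inequalities for the binomial law. *Ann. Probab.* 5, 1977.
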